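# Weak factorization of birational maps of threefolds in positive characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the weak factorization theorem for threefolds over an algebraically closed field of arbitrary characteristic. Every birational map between complete nonsingular threefolds is a composite of blowups and blowdowns with nonsingular centers, and the intermediate varieties can be taken projective when the two ends are. Resolution of singularities in dimension four is not assumed.

## 1. Introduction

This paper extends the weak factorization theorem to threefolds of positive characteristic. We first fix the terminology.

Let $k$ be an algebraically closed field. Let $f\colon X\dashrightarrow X'$ be a birational map of complete nonsingular $k$-varieties that is an isomorphism on a dense open set $U$. A *weak factorization* of $f$ is a decomposition
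$$X=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_l=X'$$
through complete nonsingular varieties, in which each arrow or its inverse is the blowup of a nonsingular center disjoint from $U$. The following theorem is due to Włodarczyk and to Abramovich, Karu, Matsuki and Włodarczyk.

**Theorem 1.1** ([W2], [AKMW]). *If $k$ has characteristic zero, then $f$ has a weak factorization.*

For threefolds of characteristic zero, Cutkosky's toroidalization theorem [C2] gives another proof, and the preprint [O] obtains strong factorization.

In positive characteristic, factorization is known for surfaces, for toric maps [Mor, W1], and for some special morphisms such as those of [D]. Abramovich and Temkin [AT1, 1.3.3] prove it in dimension $d$ under the hypothesis of functorial embedded resolution in dimension $d+1$. Perry and Schreieder [PS] have sketched a proof of resolution when the characteristic is large relative to the dimension. Our result is unconditional and places no restriction on the characteristic.

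**Theorem 1.2** (Theorem 10.1). *If $\dim X=3$, then $f$ has a weak factorization, whatever the characteristic of $k$. If $X$ and $X'$ are projective, all the $Y_i$ can be taken projective.*

The known proofs do not carry over. Those of [W2, AKMW] resolve a singular birational cobordism, which has dimension four. Those of [C1, C2] use monomialization of morphisms, which fails in positive characteristic even locally [C4]. Our proof has three steps.

First we show that two sequences of blowups dominating a given variety $T$ are connected by blowups and blowdowns over $T$ (Theorem 5.6). The cobordism between them is nonsingular, so we only have to principalize an ideal on it. Each of its points has at most two coordinates that do not define boundary components. This lets us control weighted blowups by a pair of numbers $(n,\beta)$.

Next we prove factorization along a valuation (Theorem 6.1). In the essential case, key polynomials show that a birational extension of local rings has initial forms $\bar x=\bar u^a$ and $\bar y=\bar v^m$, up to units (Lemma 7.1). The product $am$ does not increase along suitable blowups, and we show that it cannot remain constant.

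Finally, the first step lets us compare the local factorizations on a single variety, where they can be patched (Sections 9 and 10).

Several of our tools come from earlier work.

- Birational cobordisms are due to Morelli and Włodarczyk.
- Resolution by weighted blowups is due to [ATW, McQ]. Its logarithmic form is in [Q], its presentation by torus actions in [W4], and the case of plane curves in positive characteristic in [AQS].
- The polyhedra and their preparation are Hironaka's [H]. Lemma 4.2 is a graded form of an estimate familiar from the resolution of surfaces (cf. [C3, Moh]).
- Key polynomials are due to MacLane [Mac]. The invariant $am$ and the study of its stable behavior come from the work of Cutkosky and Piltant on surfaces [CP].

## 2. Statement of the result

Until Section 10 we fix a complete nonsingular threefold $X$ with function field $K$, and a simple normal crossings (SNC) divisor $D$ on $X$. Put $U=X\setminus D$.

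**Definition 2.1.** A *model* is a normal variety $Y$ with a birational morphism $Y\to X$ that is an open immersion over $U$. Its *boundary* $D_Y$ is the preimage of $D$. The model is *smooth* if $Y$ is nonsingular and $D_Y$ is SNC.

A blowup of a smooth model is *admissible* if its center is a point or a nonsingular irreducible curve, lies in the boundary, and has normal crossings with it. A *tower* is a finite sequence of admissible blowups.

Two smooth models proper over a model $T$ are *equivalent over $T$* if they are joined by admissible blowups and their inverses, through smooth models proper over $T$.

We will show that every smooth model proper over $X$ is equivalent to $X$ over $X$. Besides factorization for regular local rings of dimension two [Ab], we use the following results, which hold in every characteristic.

**(2.1) Principalization** [C3, 1.2, 1.3, 5.6]. If $Y$ is a smooth model and $V(\mathfrak a)\subset D_Y$, a tower with centers over $V(\mathfrak a)$ makes the ideal $\mathfrak a$ invertible. A proper closed subset of a nonsingular threefold becomes an SNC divisor after blowups with nonsingular centers lying over it.

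By [RG], every proper morphism of models $T\to Y$ is dominated by the blowup of an ideal $\mathfrak a$ with $V(\mathfrak a)\subset D_Y$. Hence, if $Y$ is smooth, $T$ is dominated by a tower.

**(2.2) Locally toric resolution** [W3, 7.17.1]. Call a model *locally toric* if its boundary components are normal and, étale locally, it is a toric variety with a union of invariant divisors as boundary. Such a model has a projective resolution $\operatorname{res}(Y)\to Y$ by a smooth model. It is an isomorphism over the nonsingular locus and commutes with smooth morphisms of pairs.

Applying the last property to the torus action, we see that in every toric chart $\operatorname{res}(Y)$ is pulled back from a toric resolution.

**(2.3) Toric factorization** [Mor, W1, AKMW]. Let $\Sigma'$ be a regular projective subdivision of a regular fan $\Sigma$. They are joined by regular star subdivisions and their inverses, through projective subdivisions of $\Sigma$ that contain every cone common to $\Sigma$ and $\Sigma'$. (This form follows from the functorial theorem [AT1, 1.3.3], applied to complex toric varieties.)

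## 3. Locally toric maps

On a model proper over $T$, we call a point or a curve *vertical* if it maps to a closed point of $T$. The other curves are *horizontal*.

**Lemma 3.1.** *Let $Y,Y'$ be smooth models projective over a model $T$. Suppose that the completion of $T$ at each closed point is the completion of an affine toric variety at its fixed point, in such a way that $Y$, $Y'$ and their boundaries are pulled back from projective toric modifications. Then $Y$ and $Y'$ are equivalent over $T$, through models projective over $T$.*

*Proof.* Over the generic point of a curve of $T$, the two models are regular surfaces. They become equal after finitely many blowups of points of indeterminacy, first of $Y\dashrightarrow Y'$ and then of its inverse. Only finitely many curves of $T$ are involved.

In each formal chart, the closure $C$ of such a point is a union of invariant curves. We blow up the singular points of $C$, which are fixed points, and then $C$. These blowups are admissible and preserve the hypothesis. So we may assume that $Y=Y'$ away from finitely many points $t\in T$.

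At each $t$ the two fans agree on the proper faces of the cone. Choose a regular fan that is projective over both and agrees with them on these faces, and apply (2.3) twice. Each intermediate variety is the blowup of an ideal cosupported over $t$, on $Y$ in the first half of the chain and on $Y'$ in the second. Such ideals are algebraic. We carry out the first halves at all the points $t$, and then the second halves. ∎

Let $\nu$ be a valuation of $K/k$ with residue field $k$.

**Definition 3.2.** A *chain at $\nu$* is a finite sequence of smooth models on which $\nu$ has a center, with consecutive members related by an admissible blowup or an open immersion, in either direction. For locally toric models we write $Y\approx Y'$ if $\operatorname{res}(Y)$ and $\operatorname{res}(Y')$ are joined by a chain at $\nu$.

This relation depends only on the local rings at the centers of $\nu$, which we call *germs*. By Lemma 3.1 and (2.2), a morphism of models that is pulled back from a projective toric morphism in an étale chart preserves the class of the germ.

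## 4. Weighted polynomials

Let a torus act on a nonsingular variety. In this section and the next, a *point* is an orbit, and *homogeneous* means semi-invariant. The ideal of a point is locally generated by homogeneous parameters.

We write $(z,y^\beta,x^\delta)^n$ for the ideal generated by the monomials $x^ay^bz^c$ with $c+b/\beta+a/\delta\ge n$, and similarly with fewer variables.

**Definition 4.1.** Let $I$ be an invariant ideal of order $n\geq1$ at a point $p$ of codimension at most two. If $p$ has codimension two, let $\beta$ be the supremum of the numbers $b$ such that $I\subset(z,y^b)^n$ for some homogeneous parameters $y,z$. If $p$ has codimension one, let $\beta=\infty$. We put $\operatorname{inv}(p)=(n,\beta)$ and order these pairs lexicographically.

If $\beta$ is finite, it is attained and lies in $\frac1{n!}\mathbb Z$. We have $\beta=\infty$ exactly when $I=(z^n)$ for a parameter $z$.

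Let $M$ be a lattice, let $M_0\subset M$ be a subgroup, and put $\kappa=k[M_0]$. Suppose that $\kappa[y,z]$ is graded by $M$, with $y,z$ homogeneous. Fix a rational number $\beta\ge1$, and give $y$ the *weight* $1/\beta$ and $z$ the weight $1$. A polynomial is *pure* if all its terms have the same weight. The nonzero homogeneous primes of $\kappa[y]$ are generated by $y$ or by binomials $y^Q-c$.

**Lemma 4.2.** *Let $\mathcal F$ be a set of homogeneous polynomials of weight at most $n$, one of which is monic of degree $n$ in $z$. Let $\varphi\in\kappa[y]$ be a homogeneous prime, monic of degree $Q$. Suppose that*
$$\mathcal F\subset(z-\psi,\varphi^{\beta'})^n,\qquad\beta'\ge\beta,$$
*where $\psi$ lies in the $\varphi$-adic completion of $\kappa[y]$ and $z-\psi$ is homogeneous. Then there is a polynomial $\psi_0(y)$ of degree at most $\beta$, with $z-\psi_0$ homogeneous, such that:*

1. *if $Q=1$, the elements of $\mathcal F$ are pure of weight $n$ in $\varphi$ and $z-\psi_0$;*
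2. *if $Q\ge2$ or $\beta'>\beta$, then $\mathcal F\subset\kappa\cdot(z-\psi_0)^n$.*

*Proof.* For any $\psi_0$ of degree at most $\beta$, the coefficient of $(z-\psi_0)^{n-i}$ in an element of $\mathcal F$ has degree at most $i\beta$ in $y$.

If $Q=1$, let $\psi_0$ be the truncation of $\psi$ in degrees at most $\beta$. For $i>0$ this coefficient then has order at least $i\beta$ along $\varphi$, and larger order if $\beta'>\beta$. Both claims follow.

Let $\varphi=y^Q-c$ with $Q\ge2$. It suffices to find $\psi_0$ such that $\psi-\psi_0$ has order at least $\beta$, since the coefficients with $i>0$ then vanish for reasons of degree. We may assume that $\psi\neq0$. Then some monomial $m\in\kappa[y^{\pm1}]$ has the degree of $z$.

Put $t=y^Q/c$. A homogeneous element of degree $i\deg z$ is $m^i$ times a function of $t$. It is a polynomial of degree at most $i\beta$ in $y$ exactly when this function is a Laurent polynomial with exponents in $iI$, for a fixed interval $I$ of length $\beta/Q$.

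Write the monic element as $\sum a_iz^{n-i}=\sum b_i(z-\psi)^{n-i}$, where $b_i$ has order at least $i\beta$. Let $q$ be the largest power of the characteristic dividing $n$, with $q=1$ in characteristic zero. For $0<i<q$, induction gives $a_i=b_i$, and hence $a_i=0$. Therefore
$$a_q=-(n/q)\psi^q+b_q .$$
It remains to show that $g=a_q/m^q$ is a $q$-th power, for we can then define $\psi_0$ by $a_q=-(n/q)\psi_0^q$.

Otherwise $g=h^{q/q'}$, where $q'>1$ divides $q$ and $dh/dt\ne0$. The exponents of $h$ lie in an interval of length at most $q'\beta/2$. At $t=1$, the function $h$ agrees with a $q'$-th power to order $q'\beta$, so $dh/dt$ vanishes to order at least $q'\beta-1$. Thus $q'\beta-1\le q'\beta/2$. This forces $q'=2$, $\beta=1$ and characteristic two. But then $h$ has at most two exponents, which are consecutive. So $dh/dt$ is a monomial and does not vanish at $t=1$, a contradiction. ∎

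Now let $\mathcal F$ be a homogeneous $\kappa$-module of polynomials of weight at most $n$, and let $\mathcal F_0$ be the module of their parts of weight $n$. Assume that:

- **(i)** $\mathcal F_0\ne0$, and if $\beta>1$ then $\mathcal F_0$ contains a polynomial monic of degree $n$ in $z$;
- **(ii)** $\mathcal F_0\not\subset\kappa\cdot\ell^n$ for every homogeneous $\ell$ that is pure of weight $1$.

These conditions say that $\mathcal F_0$ has invariant $(n,\beta)$ at the origin $y=z=0$. A *translation* is a homogeneous substitution $y\mapsto y+c$, $z\mapsto z+\psi(y)$, with $c\in\kappa$ and $\deg_y\psi<\beta$.

**Lemma 4.3.**

1. *$\mathcal F_0$ has order less than $n$ away from the origin, and it does not remain pure under any nontrivial translation.*
2. *Suppose that $M/M_0$ has cyclic torsion and that no translation makes $\mathcal F$ pure of weight $n$. Then the invariant of $\mathcal F$ is less than $(n,\beta)$ at every point where $\mathcal F$ vanishes.*

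*Proof.* Neither $\mathcal F$ nor $\mathcal F_0$ has order $n$ along an invariant hypersurface $g=0$. Indeed, $g^n$ would divide all the elements, contrary to (i) and (ii).

(1) The locus where $\mathcal F_0$ has order at least $n$ is stable under the torus and under scaling by the weights. If it contained a point other than the origin, it would contain an invariant hypersurface.

So a translation that keeps $\mathcal F_0$ pure fixes the origin, and it is trivial if $\beta=1$. If $\beta>1$, the roots of the monic element have order at least $\beta$ in $y$, both before and after the translation. Hence $\psi=0$.

(2) By (i), the order is everywhere at most $n$. Suppose that $\operatorname{inv}(p)\ge(n,\beta)$. Then $p$ has codimension two.

Let $\beta>1$, and let $\varphi$ define the image of $p$ in $\operatorname{Spec}\kappa[y]$. Choose parameters with $\mathcal F\subset(z',y'^\beta)^n$. Reducing the monic element modulo $\varphi$, we see that $p$ maps isomorphically onto $\varphi=0$ and that $\varphi,z'$ are parameters at $p$. Thus $z'=0$ is formally a graph $z=\psi$, and $\mathcal F\subset(z-\psi,\varphi^\beta)^n$. Lemma 4.2 contradicts the hypothesis of (2) if $Q=1$, and contradicts (ii) if $Q\geq2$.

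Let $\beta=1$. The point $p$ is a closed point of the plane over $\operatorname{Frac}\kappa$, with ideal $I$ and degree $Q$. If $Q=1$, translating $p$ to the origin makes $\mathcal F$ pure. So $Q\ge2$. Since the torsion of $M/M_0$ is cyclic, the residue field of $p$ is a simple extension. Over the algebraic closure, $V(I)$ is therefore curvilinear, and $I$ is integrally closed.

Choose a subscheme of length two in $V(I)$, with ideal $(\ell,g)$, where $\ell$ is linear and $g$ is quadratic in a complementary coordinate. A polynomial of degree at most $n$ in $(\ell,g)^n$ is a multiple of $\ell^n$. Hence $\mathcal F$ consists of multiples of $\ell^n$. It follows that $\ell^n\in I^n$, and so $\ell\in I$. The polynomial of degree one in $I$ is unique up to a scalar, so it can be taken homogeneous and defined over $\kappa$. This contradicts (ii). ∎

## 5. Principalization on cobordisms

Let $Y$ be a smooth model and let $\mathfrak a$ be an ideal with $V(\mathfrak a)\subset D_Y$. Let $P_0$ and $P_\infty$ be towers over $Y$ on which $\mathfrak a$ is invertible.

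Blow up $Y\times\mathbb P^1$ along the centers of $P_0$ in the successive strict transforms of $Y\times0$, and along those of $P_\infty$ in the strict transforms of $Y\times\infty$. We obtain a nonsingular fourfold $W$ with a $\mathbb G_m$-action, projective over $Y$. It contains $P_0$ and $P_\infty$ as fixed divisors, which we call its *ends*. The preimage of $D_Y$ together with the ends is SNC.

We will modify $W$ by weighted blowups. To stay with nonsingular varieties we present $W$ as a geometric quotient $V/G$, where $V$ is nonsingular, $V\to W$ is affine, and $G$ is a torus acting with finite stabilizers. Initially $V=W$.

Suppose that an invariant center is locally given by parameters $t_i$ with positive integral weights $w_i$. Its blowup replaces $V$ by the complement of $V(t_1',t_2',\dots)$ in $\operatorname{Spec}\mathcal O_V[e,t_i']$, where $t_i'=t_i/e^{w_i}$. It replaces $G$ by $G\times\mathbb G_m$. The new quotient is projective over the old one (see [W4]). All our centers lie in the preimage $D_V$ of $D_Y$ and have normal crossings with it. Blowups of strata of $D_V$, with weights one, will be called *combinatorial*.

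Points are now orbits of $G\times\mathbb G_m$ in $V$. Let $p\subset D_V$ be a point away from the ends. A *chart* at $p$ is a system of homogeneous parameters $x_1,\dots,x_r,y_1,\dots,y_s$ in which $D_V$ is given by $x_1\cdots x_r=0$. Homogeneous functions expand as power series in a chart, over the ring $\kappa$ of functions on $p$.

Let $A$ be the character group of the stabilizer of $p$. It has rank $0$ or $1$, and we call $p$ *ordinary* or *fixed* accordingly. We have $r+s=3+\operatorname{rank}A$. The action is free away from $D_V$ and the ends, so the degrees of the $x_i$ generate $A$. Since $D_V$ comes from $Y$, some monomial involving all the $x_i$ has degree zero. It follows that:

- $s\le2$ at every such point;
- if $s=2$, the torsion of $A$ is cyclic;
- if $s=2$ and $p$ is fixed, then $r=2$, and $x_1,x_2$ have degrees of opposite signs in $A\otimes\mathbb Q$.

**Theorem 5.1.** *The ideal $\mathfrak a\mathcal O_V$ becomes invertible after combinatorial blowups and weighted blowups away from the ends.*

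Monomial ideals can be principalized by combinatorial blowups. We do this for the Newton polyhedra of $\mathfrak a\mathcal O_V$ at the generic points of the strata. Then $\mathfrak a\mathcal O_V$ is a monomial times an ideal $J$ that vanishes identically on no stratum.

Locally, $J$ is generated by homogeneous elements of a single degree, and it contains a monomial in the $x_i$. It is trivial near the ends, because $V\to Y$ factors there through the retraction onto an end.

The *order* and the *invariant* at $p$ will mean those of the restriction of $J$ to the stratum through $p$. The order is upper semicontinuous and is unchanged by combinatorial blowups. Let $n>0$ be its maximum, and call the points of order $n$ *top points*. It suffices to eliminate them.

**Lemma 5.2.** *Without raising the maximal order, we can arrange that $\beta<\infty$ at every top point.*

*Proof.* A *top surface* is a prime divisor $Z$ of a component $E$ of $D_V$, along which $J|_E$ has order $n$. Since the order is at most $n$, such a $Z$ is locally given by $x=z=0$, where $x$ defines $E$, the parameter $z$ is not a boundary coordinate, and $J|_E=(z^n)$.

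Let $\delta\le1$ be the largest number such that $J\subset(z,x^\delta)^n$ at the generic point of $Z$. This filtration is independent of the choices because $\delta\le1$. Its ideals are primary, so the inclusion holds all along $Z$. We blow it up and divide $J$ by the $n$-th power of the center.

The new ideal is trivial on the strict transform of $E$ over $Z$. On the rest of the fiber over a point $p\subset Z$, it is generated by polynomials of degree at most $n$ in $z'$, one of them monic. So the order stays at most $n$, and there is at most one top point over $p$. That point is the origin after a homogeneous translation of $z'$, and it has the same $s$ as $p$.

A new top surface must dominate $Z$. If $\delta<1$ there is none, since $z'$ has no homogeneous translations and $\delta$ is maximal. If $\delta=1$ there is at most one, and the least power of $x$ lying in $J$ at its generic point has dropped. Thus finitely many such blowups remove all top surfaces.

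Before removing them, we prepare the top points with $s=1$. These are hypersurfaces in strata, so there are finitely many. In a chart $(x;z)$ at such a point $p$, give a term $x^az^c$ with $c<n$ the *position* $a/(n-c)$. Let $\Delta$ be the convex hull of the positions occurring in $J$, plus the positive orthant. A vertex $\alpha$ is *solvable* if a homogeneous substitution $z\mapsto z+cx^\alpha$ removes all terms at $\alpha$.

By Hironaka's preparation, there is a formal choice of $z$ with no solvable vertex. We principalize all these polyhedra by combinatorial blowups.

At a point $p'$ over $p$ with $s=1$, the old $x_i$ are monomials in the new ones and in homogeneous units. The new polyhedron has a single vertex $\alpha\neq0$, whose terms come from a face of $\Delta$. It is not solvable. Indeed, a homogeneous substitution is given by a monomial, so the face would have to be a solvable vertex of $\Delta$.

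Now remove the top surfaces. Those through $p'$ are $x_j=z=0$ with $\alpha_j>0$, and for them $\delta=\min(1,\alpha_j)$. Each blowup leaves a single unsolvable vertex. While this vertex is nonzero, the origin is the only top point over $p'$, and it lies on a top surface. When the vertex becomes zero there is no top point over $p'$, since such a point would solve the vertex. So at the end no top point has $s=1$.

Suppose finally that a top point has $s=2$ and that $J$ restricts to $(z^n)$ on its stratum. If the point is ordinary, it lies on a top surface. If it is fixed, with chart $(x_1,x_2;y,z)$, then $\deg y$ is torsion, for otherwise $z=0$ would contain a top point with $s=1$. We may assume that $\deg x_2<0\le\deg z$. The generators of $J$ have degree $n\deg z$, so all their terms of degree less than $n$ in $z$ are divisible by $x_1$. Then $x_1=z=0$ is a top surface. Both cases are impossible. ∎

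From now on all top points have $s=2$ and $\beta<\infty$. There are finitely many of them, since otherwise they would fill a hypersurface of a stratum.

At a top point $p$, choose a chart $(x;y,z)$ in which $J\subset(z,y^\beta)^n$ on the stratum. The parts of weight $n$ form a module $\mathcal F_0$ satisfying (i) and (ii). If $p$ is fixed, its *axis* $Z_j$ is the ordinary point that is dense in $x_j=y=z=0$. If $p$ is ordinary, we put $Z_1=p$.

**Remark 5.3.** If $J\subset(z,y^\beta)^n$ modulo $x_j$, then $\operatorname{inv}(Z_j)=\operatorname{inv}(p)$. Otherwise the parts of weight $n$ along $Z_j$ would be multiples of some $\ell^n$. Let $x'$ be the other boundary coordinate, and scale $\ell$ to be regular and not divisible by $x'$. Setting $x'=0$ contradicts (ii).

In particular, combinatorial blowups preserve the invariants of top points, since the points over $p$ are origins of the new charts and axes of this kind.

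Give a term $x^ay^bz^c$ with $c+b/\beta<n$ the position $a/(n-c-b/\beta)$, and form the polyhedron $\Delta$ as before. In a substitution
$$y\mapsto y+c\,x^{\alpha/\beta},\qquad z\mapsto z+\sum_{i<\beta}c_i\,y^ix^{(1-i/\beta)\alpha},$$
we say that the added terms have position $\alpha$. A vertex $\alpha$ is *solvable* if a homogeneous substitution of this form removes all terms at $\alpha$.

Solving a vertex shrinks $\Delta$ and removes that vertex permanently. This process ends. Indeed, $\Delta$ always contains the position $\alpha_0$ of a fixed monomial in $J$. By homogeneity, the positions of substitutions lie in finitely many arithmetic progressions whose differences have positive entries. Only finitely many of them lie outside the interior of $\alpha_0+\mathbb R^r_{\ge0}$.

We call $p$ *simple* if it has a chart in which $\Delta$ has a single vertex $\alpha$, and this vertex is not solvable. Note that $\alpha\ne0$. Ordinary top points are simple, and after combinatorial blowups all top points are simple. The *center* of an ordinary top point is the filtration $(z,y^\beta,x^\alpha)$.

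**Lemma 5.4.** *Let $p$ be simple, and let $\alpha_j>0$.*

1. *The center of $Z_j$ is independent of the chart, and equals $(z,y^\beta,x_j^{\alpha_j})$.*
2. *After blowing up this filtration, every point over $p$ has smaller invariant, with one exception. If $\alpha$ has a second nonzero entry, the origin of the $x_j$-chart is simple, has the same invariant, and has $\alpha_j=0$.*

*Proof.* (1) Suppose that $J\subset(z',y'^\beta,x_j^\delta)^n$ in some chart at $Z_j$, with $\delta>0$. We claim that $\delta\le\alpha_j$ and that this filtration equals $(z,y^\beta,x_j^\delta)$. Applying the claim both to $p$ and to $Z_j$ proves (1).

Modulo $x_j$ the two filtrations agree. This is clear if $\beta=1$, and follows from the orders of the roots of a monic element if $\beta>1$. By the implicit function theorem we may therefore assume that
$$y'=y+c(x_j),\qquad z'=z+\sum_{i<\beta}c_i(x_j)y^i ,$$
where $c$ and the $c_i$ vanish at $x_j=0$. Their coefficients may involve negative powers of the other boundary coordinate.

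Order positions lexicographically, with the $j$-th entry first. Let $\alpha^*$ be the least position in this substitution, or $\infty$ if it is trivial. If $\alpha^*<\alpha$ and $\alpha^*_j<\delta$, the terms at $\alpha^*$ give a nontrivial translation that keeps $\mathcal F_0$ pure. This contradicts Lemma 4.3(1). So $\alpha^*\ge\alpha$ or $\alpha_j^*\ge\delta$.

If $\delta>\alpha_j$, it follows that $\alpha^*\ge\alpha$, and the terms of position $\alpha$ in the substitution solve the vertex. Hence $\delta\le\alpha_j$. Then $\alpha^*_j\ge\delta$ in both cases, so the filtrations agree.

(2) The fiber over $p$ is the complement of the origin in $\operatorname{Spec}\kappa[x_j',y',z']$. Where $x_j'=0$, the new ideal restricts to $\mathcal F_0$ on the stratum. The same holds on the whole fiber if $\alpha$ has a second nonzero entry. In these cases Lemma 4.3(1) applies, and at the origin of the $x_j$-chart the terms at the vertex are unchanged.

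In the remaining case, the restriction is generated by the initial forms at $\alpha$, which are polynomials in $y',z'$ over $\kappa[x_j'^{\pm1}]$. No translation makes them pure, and Lemma 4.3(2) applies. ∎

**Lemma 5.5.** *Let $Z$ be an ordinary top point, and let $p\neq Z$ be a point in its closure. Then $p$ is a fixed top point and $\operatorname{inv}(Z)\le\operatorname{inv}(p)$. If $p$ is simple and equality holds, then $Z=Z_j$ for some $j$ with $\alpha_j>0$.*

*Proof.* The point $p$ is fixed because it has smaller dimension, and it is a top point by semicontinuity of the order. We argue by induction on the value of $\beta$ at $p$, working near $p$. After combinatorial blowups we may assume that $p$ is simple.

If $Z$ is an axis with $\alpha_j>0$, we use Remark 5.3. Otherwise we blow up all such axes as in Lemma 5.4. This does not affect $Z$, and its closure now contains a point $p'$ over $p$ with smaller invariant. By induction, $\operatorname{inv}(Z)\le\operatorname{inv}(p')<\operatorname{inv}(p)$. ∎

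*Proof of Theorem 5.1.* Apply Lemma 5.2, make all top points simple, and let $(n,\beta)$ be the largest invariant. Let $Z$ be an ordinary point with this invariant. By Lemmas 5.5 and 5.4(1), its center extends to a weighted center along the closure of $Z$.

Blowing up this center lowers the number of ordinary points with invariant $(n,\beta)$, and keeps the fixed ones simple. Each of these fixed points has an axis with the same invariant. So after finitely many steps the largest invariant has dropped. Since $\beta\in\frac1{n!}\mathbb Z$, repeating the process eliminates all top points. We conclude by induction on $n$. ∎

**Theorem 5.6.** *Let $Y$ be a smooth model and let $T\to Y$ be a proper morphism of models. Any two towers over $Y$ that dominate $T$ are equivalent over $T$, through models projective over $Y$.*

*Proof.* Choose $\mathfrak a$ whose blowup dominates $T$, and extend the two towers so that $\mathfrak a$ is invertible on them. Apply Theorem 5.1. The ends change only by admissible blowups, and we obtain an invariant morphism $W\to T$.

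Choose a linearized relatively ample line bundle on $W$, and let $Y_c$ be the quotient by $\mathbb G_m$ after twisting by $c\in\mathbb Q$. For $c$ strictly between the weights of the two ends, $Y_c$ is a model that is projective over $Y$ and maps to $T$. Near the two extreme weights it equals the corresponding end. It changes only at finitely many critical values $c$, where there are morphisms $Y_{c-}\to Y_c\leftarrow Y_{c+}$.

Apply Luna's slice theorem for diagonalizable groups [AT2] at the closed semistable orbits of $V$. Étale locally on $Y_c$, this diagram is pulled back from the corresponding diagram of quotients of an affine space by a diagonalizable group, and the boundary is given by coordinates. So it is a diagram of projective toric morphisms. By (2.2) and Lemma 3.1, $\operatorname{res}(Y_{c-})$ and $\operatorname{res}(Y_{c+})$ are equivalent over $Y_c$, through models projective over $Y_c$. ∎

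## 6. Valuations of threefolds

In this section and the next two we prove the following theorem.

**Theorem 6.1.** *Let $X'$ be a smooth model proper over $X$, and let $\nu$ be a valuation of $K/k$ with residue field $k$. Then $X\approx X'$.*

On a model, consider the functions that are units off the boundary near the center of $\nu$. Let $r\leq 3$ be the largest rational rank of the group of their values, over all models. By (2.1), it is attained on a tower over $X$. The case $r=0$ is trivial.

A rational relation among the values of the boundary parameters can be removed by blowing up strata. So there are germs $R$ and $S$ of towers over $X$ and $X'$ such that $S$ dominates $R$, and each has exactly $r$ boundary parameters, with independent values.

### 6.1. The case $r=3$

The parameters of $R$ are monomials in those of $S$, times units, with independent exponents. Their orders along the three boundary divisors of $S$ span a cone. Let $R'$ be the corresponding toric germ over $R$.

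Cutting the cone of $R$ by the hyperplanes that bound this cone gives a projective subdivision, so $R'\approx R$. The ring $S$ dominates $R'$ and is quasi-finite over it. By Zariski's Main Theorem, $S=R'$.

### 6.2. The case $r=2$

Let $x,y,z$ and $u,v,w$ be parameters of $R$ and $S$, with boundaries $xy=0$ and $uv=0$. Let $\Lambda_R\subset\Lambda_S$ be the groups generated by the values of the boundary parameters. Write
$$\frac{dx}x\wedge\frac{dy}y\wedge dz=\mathrm{Jac}\cdot\frac{du}u\wedge\frac{dv}v\wedge dw .$$
Then $\mathrm{Jac}\in S$ is a monomial times a unit, and blowups of strata do not change its value.

We may assume that only finitely many monomials in $u,v$ have value at most $\nu(\mathrm{Jac})$. This is automatic if $\Lambda_S$ is archimedean.

Otherwise, let $\nu_1$ be the finest coarsening of $\nu$ that kills the proper nonzero convex subgroup of $\Lambda_S$. After blowups of strata, the center of $\nu_1$ on $R$ is not closed. So its local rings on $R$ and $S$ have dimension at most two, and the second is an iterated quadratic transform of the first.

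Realize these transforms by a tower. Restore domination by (2.1), with centers that do not contain the center of $\nu_1$, and restore independence by blowing up strata. Now $\nu_1(\mathrm{Jac})=0$, which gives the required finiteness.

Expand $z$ in $k[[w]][[u,v]]$. Let $M$ be its monomial of least value, with coefficient $g(w)$. Then $\nu(M)\le\nu(\mathrm{Jac})$.

If $g(0)\ne0$ and $\nu(M)\in\Lambda_R$, we subtract from $z$ a multiple of the Laurent monomial in $x,y$ with this value, so as to cancel $g(0)$. That monomial lies in $S$, and $\mathrm{Jac}$ is unchanged. After finitely many steps, $g(0)=0$ or $\nu(M)\notin\Lambda_R$.

After blowups of strata, the new $z$ is a parameter of $R$, the ring $S$ dominates $R$, and $z=Mh$ with $h\in S$ and $h(0,0,w)\neq0$. There are two cases.

- If $h$ is a unit, a regular toric modification in $x,y,z$ replaces $\Lambda_R$ by $\Lambda_R+\mathbb Z\nu(z)$, without raising $\nu(\mathrm{Jac})$. Blowups of strata of $S$ restore domination. The index $[\Lambda_S:\Lambda_R]$ has dropped, and we repeat the argument.
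- If $h$ is not a unit, take the cone spanned by $(0,0,1)$ and the orders of $(x,y,z)$ along $u=0$ and $v=0$. The ring $S$ is quasi-finite over the corresponding toric germ, and we conclude as in 6.1.

The case $r=1$ occupies the next two sections.

## 7. Key polynomials at free germs

Assume that $r=1$. A *chart* of a germ $S$ consists of $u,v,w\in K$ and rational *radii* $\rho_v,\rho_w$ with the following property. The functions $u,v,w$ define an étale map from $\operatorname{Spec}S$ to the affine toric variety of the cone spanned by
$$(1,\rho_v,\rho_w),\quad(0,1,0),\quad(0,0,1),$$
the closed point maps to the fixed point, and the boundary corresponds to the first ray. A germ is *free* if it has a chart.

Let $\mu=\mu_S$ be the valuation of the boundary divisor, normalized by $\mu(u)=1$. It is monomial, with $\mu(v)=\rho_v$ and $\mu(w)=\rho_w$. Let $G_S$ be the associated graded ring of $S[1/u]$, and write $\bar g$ for the initial form of $g$.

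The ring $G_S$ is regular, and $(\bar v,\bar w)$ is its only maximal homogeneous ideal. Any two elements whose initial forms generate this ideal form a chart together with $u$. A unit of $S[1/u]$ is a power of $u$ times a unit of $S$.

We have $\nu(v)>\rho_v\nu(u)$. Moreover, $\nu(v)$ is either a rational multiple of $\nu(u)$ or larger than all its multiples. Otherwise, blowing up an ideal $(u^iv,u^N)$ would show that $r\ge2$.

Let $\rho\ge\rho_v$ be rational, with $\rho\,\nu(u)\le\nu(v)$. The star subdivision at $(1,\rho,\rho_w)$ gives a free germ $S_1\approx S$. We say that it is obtained by *enlarging $\rho_v$ to $\rho$*. Its chart is as follows.

- If $\rho\,\nu(u)<\nu(v)$, the coordinates are unchanged.
- If $\rho\,\nu(u)=\nu(v)$ and $\rho=P/Q$ in lowest terms, the coordinates are $u^iv^j$, $v^Q/u^P-c$ and $w$, where $iQ+jP=1$ and $c\in k^*$. When $Q=1$ we use instead $u$, $v-cu^P$ and $w$.

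Suppose that $S$ dominates a free germ $R$ with chart $(x,y,z)$. Then $x$ is a unit times $u^a$ for a positive integer $a$, and $\mu(y)\ge a\rho_y$. If we enlarge $\rho_y$ to any number at most $\mu(y)/a$, then $S$ still dominates $R$. We write $\hat B\subset\hat R$ for the subring of series that do not involve $z$.

**Lemma 7.1.** *Suppose that $S$ dominates $R$, that $S\ne R$, and that $\mu(y)=a\rho_y$. Then $S$ has a chart in which $\bar y$ is a unit times $\bar v^m$, with $m\geq1$.*

*Proof.* The local rings of $X$ are factorial, and all models agree with $X$ off the boundary. Hence $R[1/x]$ and $S[1/u]$ are localizations of one local ring of $X$, and $S[1/u]$ is a localization of $R[1/x]$. The denominators have unit initial forms in $G_S$.

If $\mu=a\mu_R$, then $G_S$ is a localization of $G_R$ that dominates it. So $G_S=G_R$, and $S=R$ by Zariski's Main Theorem. Thus $\mu\neq a\mu_R$.

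We now replace $R$ by $\hat R$, and $S$ by the localization of $S\otimes_R\hat R$ at the closed point. This does not change $\hat S$, where the conclusion can be tested, and $S[1/u]$ remains a localization of $R[1/x]$.

The kernel of $G_R\to G_S$ is a nonzero homogeneous prime that does not contain $\bar y$. So there is $g_0\in R[1/x]$ with $\mu(g_0)>a\mu_R(g_0)$ whose initial form in $G_R$ is regular in $z$. By Weierstrass division by powers of $g_0$, every element of $R[1/x]$ is congruent to a polynomial in $z$ over $\hat B[1/x]$, modulo elements of arbitrarily large value under $\mu$.

The form $\bar y$ is not a unit, because $S$ dominates $R$. Let $f$ be a prime factor, and write $\bar y=f^mh$ with $f\nmid h$. Consider the rank two valuation $\omega=(\mu,\operatorname{ord}_f)$. The graded ring of $S[1/u]$ for $\omega$ is $\Lambda=(G_S/f)[f]$.

Put $L=\operatorname{Frac}\hat B$. Its graded ring is $k[\bar x^{\pm1},\bar y^{\pm1}]$. Let $H$ be the graded ring of $L[z]$. We have shown that

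$$H\subset\Lambda[1/\bar y],\ \text{ and each homogeneous element of }\Lambda\text{ is }g/g'\text{ with }g,g'\in H\text{ and }g'\text{ a unit of }\Lambda. \tag{7.1}$$

In particular, some polynomial in $L[z]$ has an initial form that is transcendental over $k[\bar x^{\pm1},\bar y^{\pm1}]$. Take one of least degree, with initial form $\Phi$. It is a key polynomial in the sense of MacLane. The initial forms of polynomials of smaller degree are algebraic, so they generate a graded field $H_0$. Expanding in powers of the key polynomial gives $H=H_0[\Phi]$. Every homogeneous element of $H_0$ has a power that is a constant times a monomial in $\bar x,\bar y$.

Let $o$ be the order function on a branch of $G_S/f$ at its maximal homogeneous ideal, extended to $\Lambda$ by $o(f)=0$. On homogeneous elements define the valuation
$$\lambda=o-\frac{o(h)}m\operatorname{ord}_f .$$
It vanishes on $\bar x$ and $\bar y$, and hence on $H_0$. It also vanishes on the units of $\Lambda$.

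If $\lambda(\Phi)<0$, then $\lambda\le0$ on $H$, and by (7.1) on $\Lambda$. This is false for a nonzero homogeneous nonunit of $G_S/f$. So $\lambda\ge0$ on $H$ and on $\Lambda$. But $\lambda(f)=-o(h)/m$. Therefore $h$ is a unit.

Now (7.1) shows that $(G_S/f)[f^{\pm1}]$ is a localization of $H_0[\Phi]$. Thus $G_S/f$ is normal, its maximal homogeneous ideal is principal, and $f$ is a regular parameter of $G_S$. ∎

## 8. Behavior of the complexity under blowups

We keep the assumption $r=1$, and suppose that Theorem 6.1 fails. A *pair* consists of free germs $R\approx X$ and $S\approx X'$, with $S$ dominating $R$, together with charts as in Lemma 7.1. Its *complexity* is $d=am$. By our supposition, such germs are never equal.

Let $S$ dominate $R$, let $\zeta\in z+\hat B[1/x]$, and write
$$\frac{dx}x\wedge dy\wedge d\zeta=\mathrm{Jac}\cdot\frac{du}u\wedge dv\wedge dw .$$
The element $\mathrm{Jac}$ is independent of $\zeta$, and is a unit times a power of $u$. The derivations $u\partial_u,\partial_v,\partial_w$ lower $\mu$ by at most $0,\rho_v,\rho_w$. Hence
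$$\theta:=\mu(\mathrm{Jac})+\rho_v+\rho_w-\mu(y)-\mu(\zeta)\ge0. \tag{8.1}$$

Pairs exist. Start with the germs of Section 6 and enlarge $\rho_y$ to $\mu(y)/a$. If $\bar y$ is not a unit, Lemma 7.1 applies. If $\bar y$ is a unit, this step either replaces $a$ by a proper divisor or replaces $y$ by $y-cx^P$. We repeat. While $a$ is constant and $\bar y$ remains a unit, $\mu(y)$ increases, so the process ends by (8.1).

From now on we consider only pairs of minimal complexity $d$. Put $\omega=(\mu,\operatorname{ord}_{\bar v})$.

**Lemma 8.1.** *There is $\zeta\in z+\hat B[1/x]$ such that $\bar\zeta$ is a unit times $\bar v^{m'}$, with*
$$m'\ge m\quad\text{and}\quad\omega(\zeta)\notin\mathbb Z\omega(x)+\mathbb Z\omega(y).$$

*Proof.* Start with $\zeta=z$, and write $\bar\zeta=\bar v^{m'}h$ with $\bar v\nmid h$. If $h$ is a unit and $\omega(\zeta)=\omega(x^iy^j)$, subtract the multiple of $x^iy^j$ that cancels the constant term of $h$. Then $\omega(\zeta)$ increases or $h$ ceases to be a unit.

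If infinitely many steps occur at one value of $\mu$, we pass to the limit, and $\mu(\zeta)$ increases. By (8.1), $\mu(\zeta)$ can increase only finitely often. So we reach a $\zeta$ for which $h$ is not a unit or $\omega(\zeta)\notin\mathbb Z\omega(x)+\mathbb Z\omega(y)$.

It remains to show that $h$ is a unit and $m'\ge m$. For this purpose we enlarge $\rho_v$ slightly, and $\rho_y$ accordingly. This replaces $\bar y$ and $\bar\zeta$ by their lowest terms in $v$ and preserves the complexity. We may then truncate the series $z-\zeta$, so that $(x,y,\zeta)$ is a chart of $R$. Enlarge $\rho_\zeta$ to $\mu(\zeta)/a$.

- If $h$ is not a unit, Lemma 7.1 applied to $\zeta$ gives $m'=0$. Then $\bar y$ and $\bar\zeta$ have no common factor, so $S$ is quasi-finite over $R$. Hence $S=R$, which is excluded.
- If $h$ is a unit and $m'=0$, then $a\nmid\mu(\zeta)$. The enlargement replaces $a$ by a proper divisor and preserves $m$, so it lowers the complexity.
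- If $h$ is a unit and $0<m'<m$, exchanging $y$ and $\zeta$ lowers the complexity. ∎

The last condition in Lemma 8.1 implies that $\zeta$ maximizes $\omega$ on $z+\hat B[1/x]$. We put $\beta=m'/m\ge1$, and compute $\theta$ with this $\zeta$.

We now construct a new pair. Let $\rho$ be the largest number such that $\rho\,\nu(u)\le\nu(v)$ and such that the leading terms $u^bv^m$ of $y$ and $u^cv^{m'}$ of $\zeta$ still have least value for the monomial valuation $\mu'$ with radii $\rho,\rho_w$. Then $\rho>\rho_v$. Inequality (8.1) for $\mu'$ gives
$$\theta-(m+m'-1)(\rho-\rho_v)\ge0, \tag{8.2}$$
so $\rho$ is finite.

Enlarge $\rho_v$ to $\rho$, and $\rho_y$ to $\mu'(y)/a$. Call the resulting germs $S_1$ and $R_1$, and mark their data with the subscript $1$.

Modulo $w$, the $\mu'$-initial forms $\bar x,\bar y,\bar\zeta$ lie in $k[u^{\pm1},v]$. The first is a constant times $u^a$. The other two have degrees $m$ and $m'$ in $v$, with unit leading coefficients. Thus the extension
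$$k[\bar x^{\pm1},\bar y]\subset k[u^{\pm1},v] \tag{8.3}$$
is free of rank $d$.

The center of $\nu$ determines a homogeneous prime $\pi$ of the larger ring, of degree $Q$ in $v$. It lies over a homogeneous prime $\varphi$ of the smaller ring, of degree $Q'$ in $\bar y$.

**Lemma 8.2.** *The germs $R_1,S_1$ form a pair of complexity $d$, with a chart $(u_1,v_1,w)$ of $S_1$. Moreover $\beta_1\le\beta$, and the inequality is strict if $Q'\ge2$.*

*Proof.* Modulo $w$, the initial form of the new coordinate $y_1$ is a local generator of $\varphi$. So Lemma 7.1 applies, and $\bar y_1$ is a unit times $\bar v_1^{m_1}$. The graded residue degree of $\pi$ over $\varphi$ is $a_1$. Hence the local degree of (8.3) at $\pi$ is
$$a_1m_1\cdot\operatorname{ord}_\pi(\bar v_1\bmod w)\le d .$$
By minimality, $a_1m_1=d$. It follows that $(u_1,v_1,w)$ is a chart and that $\pi$ is the only prime over $\varphi$.

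Let $F(Z)$ be the characteristic polynomial of $\bar\zeta$ in (8.3). Comparing degrees in $v$, we see that its coefficient of $Z^{d-i}$ has degree at most $i\beta$ in $\bar y$. By Lemma 8.1, the highest term of $\bar\zeta$ is not that of a polynomial in $\bar x^{\pm1},\bar y$. So $F$ is not of the form $(Z-\psi_0)^d$.

By the maximality of $\zeta_1$, the element $\zeta-\zeta_1\in\hat B_1[1/x_1]$ has value at least $\mu'(\zeta)$. Let $\psi$ be its component in that degree, taken modulo $w$. Then $\bar\zeta-\psi$ has order at least $m_1'=\beta_1m_1$ at $\pi$. Since $\pi$ is the only prime over $\varphi$, we get
$$F\in(Z-\psi,\varphi^{\beta_1})^d .$$
If $\beta_1>\beta$, or if $\beta_1=\beta$ and $Q'\ge2$, this contradicts Lemma 4.2(2). ∎

*End of the proof of Theorem 6.1.* Iterate the construction. Since $\beta\in\frac1d\mathbb Z$, it is eventually constant. From then on $Q'=1$, so $x$ is unchanged and $a_1=Qa$. Since $a\le d$, eventually $Q=1$ as well. Then $u,w,x,a,m,m'$ are all unchanged.

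We normalize $v_1$ by a power of $u$ so that its radius is $\rho$. The changes of coordinates now preserve $\mu(\mathrm{Jac})$. By (8.2) and the maximality of $\zeta_1$,
$$\theta_1\le\theta-(\rho-\rho_v).$$

Each new radius $\rho$ is either an integer, or a number at which a term of lower degree in $v$ reaches the value of the leading term of $y$ or $\zeta$. In both cases $\rho\in\frac1{m'!}(\mathbb Z+\mathbb Z\rho_w)$. The radii therefore tend to infinity, which contradicts (8.1). ∎

## 9. Patching

Let $T$ be a model. Smooth models proper over $T$ are *vertically equivalent* if they are joined by admissible blowups with vertical centers and their inverses. A horizontal curve has a strict transform on every vertically equivalent model, and we denote it by the same letter.

For a horizontal curve $C\subset D_Y$, let $b_C(Y)$ be obtained by blowing up points until $C$ is an admissible center, and then blowing up $C$.

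**Lemma 9.1.** *The vertical class of $b_C(Y)$ depends only on $C$ and on the vertical class of $Y$. For distinct horizontal curves $C,C'$ on $Y$, the operations $b_C$ and $b_{C'}$ commute.*

*Proof.* Let $Z$ be an admissible curve, let $p\in Z$, and let $F$ be the fiber of $\mathrm{Bl}_ZY$ over $p$. Then
$$\mathrm{Bl}_Z\mathrm{Bl}_pY=\mathrm{Bl}_F\mathrm{Bl}_ZY . \tag{9.1}$$
Taking $Z=C$ shows that $b_C(Y)$ is well defined and unaffected by blowups of points. The second assertion will follow from the first, since blowups of points separate $C$ from $C'$.

It remains to compare $b_C(Y)$ and $b_C(\mathrm{Bl}_ZY)$ for a vertical admissible curve $Z$. Call $p\in C\cap Z$ *good* if $C$, $Z$ and the boundary components are coordinate subspaces for one system of parameters at $p$.

If all points of $C\cap Z$ are good, we make $C$ admissible by blowing up points off $Z$. Then $\mathrm{Bl}_C\mathrm{Bl}_ZY$ and $\mathrm{Bl}_Z\mathrm{Bl}_CY$ differ by standard flops over $C\cap Z$. They become equal after blowing up the flopping curves, which are vertical and admissible.

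Suppose that the comparison fails for $(Y,Z)$, and choose a point $p$ that is not good. By (9.1), it also fails for $(\mathrm{Bl}_pY,Z)$ or for $(\mathrm{Bl}_ZY,F)$. Continuing, we obtain an infinite sequence. The second alternative occurs infinitely often, since blowups of points separate distinct curves.

Let $p_1,p_2,\dots$ be the points at which it occurs, with local rings $(O_i,\mathfrak m_i)$. Each lies over the preceding one, so some branch of $C$ passes through all of them. The first blowup of the second kind turns $\mathfrak m_i$ into the ideal of $F$, and the next one blows up the strict transform of $F$. Hence $\mathfrak m_iO_{i+2}$ is principal.

Choose $t\in\bigcup\mathfrak m_i$ of least order on the branch, say $t\in\mathfrak m_i$. Then $\mathfrak m_jO_{j+2}=(t)$ for all $j\ge i$, so $t$ generates the maximal ideal of $\bigcup O_j$. Every element of this union that does not vanish on $C$ is therefore a unit times a power of $t$.

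It follows that for large $j$ the curve $C$ is nonsingular at $p_j$, with parameter $t$. Moreover, $t=0$ is the only boundary component through $p_j$ that does not contain $C$. The current curve $Z$ lies over $p_i$, and so it lies in $t=0$. Since $Z$ has normal crossings with the boundary, $p_j$ is good. This is a contradiction. ∎

**Proposition 9.2.** *Let $Y,Y'$ be smooth models proper over $T$, and let $T=\bigcup T_i$ be a finite open cover. If the restrictions of $Y$ and $Y'$ are equivalent over each $T_i$, then $Y$ and $Y'$ are equivalent over $T$.*

*Proof.* Choose an equivalence over each $T_i$. Over the generic point $\eta$ of a curve of $T$, all the models involved are regular surfaces. Let $Y_\eta^*$ be the least regular surface dominating all of them. For all but finitely many $\eta$ it equals each of them.

For any of these models $N$, apply the operations $b_C$ corresponding to the quadratic transforms from $N_\eta$ to $Y^*_\eta$, for all $\eta$. By Lemma 9.1, the resulting vertical class $b(N)$ is independent of the order. It is also the same for consecutive members of each equivalence. Indeed, a vertical blowup does not affect it, and a horizontal blowup can be taken as the first operation.

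So we may replace $Y,Y'$ by towers representing $b(Y),b(Y')$. They are now vertically equivalent over each $T_i$, and equal away from finitely many points of $T$. For each such point $t$, choose $T_i\ni t$ and perform only those steps of the vertical equivalence whose centers lie over $t$. These steps glue with the identity over $T\setminus\{t\}$. ∎

## 10. Factorization of birational maps

We can now prove the main theorem.

**Theorem 10.1.** *Let $k$ be an algebraically closed field of any characteristic. Let $f\colon X\dashrightarrow X'$ be a birational map of complete nonsingular threefolds over $k$ that is an isomorphism on a dense open set $U$. Then $f$ has a weak factorization*
$$X=Y_0\dashrightarrow Y_1\dashrightarrow\cdots\dashrightarrow Y_l=X'$$
*with the following properties.*

1. *There is an index $i_0$ such that $Y_i\to X$ is a projective morphism for $i\le i_0$, and $Y_i\to X'$ is a projective morphism for $i\ge i_0$. In particular, if $X$ and $X'$ are projective, so are all the $Y_i$.*
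2. *If $X\setminus U$ and $X'\setminus U$ are SNC divisors, then so is each $Y_i\setminus U$, and the centers have normal crossings with these divisors.*

*Proof.* By (2.1) we may assume that both complements are SNC divisors and that $X'$ dominates $X$. Then $X'$ is a smooth model proper over $X$.

For each valuation $\nu$ with residue field $k$, Theorem 6.1 gives a chain at $\nu$ from $X$ to $X'$. The valuations having a center on every member of this chain form an open subset of the Riemann–Zariski space. By quasi-compactness, finitely many such subsets cover it.

Compactify each member of these finitely many chains to a model proper over $X$, and let $T$ be a complete model dominating all the compactifications. Let $T_i\subset T$ be the open set that maps into every member of the $i$-th chain. The $T_i$ cover $T$.

Let $Y$ be a member of the $i$-th chain. Its preimage in $T$ is proper over $Y$. Choose a tower over $Y$ dominating this preimage, and restrict it over $T_i$. By Theorem 5.6, its class over $T_i$ does not depend on the tower.

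This class is the same for consecutive members of the chain. Indeed, a tower restricts to a tower over an open subset, and a tower over an admissible blowup of $Y$ is a tower over $Y$. So towers over $X$ and $X'$ that dominate $T$ are equivalent over every $T_i$. By Proposition 9.2 they are equivalent over $T$. This gives a weak factorization $N_0,\dots,N_h$ with property (2).

To obtain (1), use [RG] to choose a model $T'$ that dominates all the $N_j$ and is projective over both $X$ and $X'$. Choose a tower $P_j$ over each $N_j$ that dominates $T'$. Two consecutive towers $P_j,P_{j+1}$ are both towers over the lower of $N_j,N_{j+1}$. By Theorem 5.6 they are joined through models that dominate $T'$ and are projective over that lower model. These models are therefore projective over $T'$, and hence over $X$ and $X'$. The chain from $X$ up to $P_0$, across to $P_h$, and down to $X'$ has both properties. ∎

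**Corollary 10.2.** *Over an algebraically closed field of any characteristic, the dual complexes of any two SNC compactifications of a nonsingular threefold are simple homotopy equivalent.*

*Proof.* An admissible blowup preserves the simple homotopy type of the dual complex, by the combinatorial argument of [P]. Apply Theorem 10.1(2). ∎
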